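\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\PP}{\mathbb P^1}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fpr}{{\rm fpr}}
\newcommand{\Mon}{{\rm Mon}}
\newcommand{\OR}{{\rm OR}}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}

\begin{document}

\title[Low-genus monodromy groups of product type]{Low-genus primitive monodromy groups of product type and curves of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:X\to\PP_{\mathbb C}$ be an indecomposable covering of degree $n$ and genus $g$ with monodromy group of product type. We show that if $n>10^4$ and $g<\max\{2,\sqrt n/5000\}$, then $f$ is built explicitly from a curve of arithmetic genus two mapping to an elliptic curve or to $\Gm$. This confines the sporadic product-type coverings of genus $0$ and $1$ to degrees at most $10^4$. The same construction, together with quotients of isogenies, gives all indecomposable coverings of fixed genus and large degree whose monodromy group is not $A_n$ or $S_n$.
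\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\to\PP$ be a branched covering of degree $n$ by a compact connected Riemann surface of genus $g$. Assume $f$ is indecomposable, so that $G=\Mon(f)\le S_n$ is primitive. The genus-$0$ program asks for all such coverings with $g\le1$ and $G\ne A_n,S_n$, in every degree.

The work on this problem follows the Aschbacher--O'Nan--Scott theorem. Affine groups are treated in \cite{GT,Neu,MSW}, groups with two minimal normal subgroups in \cite{Shih,GMN}, twisted wreath products in \cite{GT}, and groups of diagonal type in \cite{Asch}. Apart from almost simple groups, this leaves product type. We use the term broadly, and call a primitive group $G$ of {\it product type} if
\[
L^t\le G\le S_\ell\wr S_t,\qquad t\ge2,\qquad n=\ell^t,
\]
in the product action, for a nontrivial transitive perfect group $L\le S_\ell$.

For the usual product type, Guralnick and Neubauer \cite{GN} bound $t$, and in genus $0$ they obtain $t\le5$. Groups $L$ of Lie rank one are treated in \cite{FGM1}. Neftin and Zieve \cite{NZ2} show that, once $\ell$ exceeds an unspecified constant depending on $g$, one has $t=2$ and the ramification type lies in a table. For rational functions, results in all degrees are announced in the report \cite{Wang}. As we recall it, that report covers alternating $L$ with a smaller bound than ours, and we claim no priority for the degree bound when $g=0$ and $L$ is alternating.

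Here we give an explicit degree bound for every $L$ and every $g$. Above this bound we determine the coverings themselves, rather than their groups and ramification types. They all come from the following construction.

Let $E$ be an elliptic curve or $\Gm$, with projective model $\bar E$. A {\it reflection} of $E$ is a map $u\mapsto c-u$ in the group law of $E$. A {\it theta map} is a degree-$\ell$ covering $\vartheta:C\to\bar E$ of one of the following kinds, where $a,b>0$, $a+b=\ell$, and the named points are distinct:
\begin{itemize}
\item[(a)] $E$ is elliptic and $g_C=2$;
\item[(b)] $E=\Gm$, $g_C=1$, and ${\rm div}\,\vartheta=\ell(P_1-Q_1)$;
\item[(c)] $E=\Gm$, $g_C=0$, and ${\rm div}\,\vartheta=a(P_1-Q_1)+b(P_2-Q_2)$;
\item[(d)] $E=\Gm$, $g_C=0$, and ${\rm div}\,\vartheta=\pm(aP_1+bP_2-\ell Q_1)$.
\end{itemize}
Gluing each $P_i$ to $Q_i$, or all three points in case (d), gives a curve of arithmetic genus two.

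Let $\Gamma$ be a finite cyclic group acting faithfully on $C$ and on $E$, compatibly with $\vartheta$. Let $\nu$ be a reflection of $E$ normalizing $\Gamma$. In case (d) with $\Gamma=1$ we also allow $\nu(u)=\pm u$. Put $Z=C/\Gamma$ and $T=\bar E/\Gamma$. Let $h:Z\to T$ be induced by $\vartheta$, and let $\sigma\in{\rm Aut}(T)$ be induced by $\nu$. Let $X$ be the smooth model of the curve
\begin{equation}\label{eq:X}
\bigl\{\{z,z'\}\subset Z\ :\ z\ne z',\ h(z')=\sigma h(z)\bigr\}.
\end{equation}
If $X$ is irreducible and $T/\langle\sigma\rangle\cong\PP$, we call $X\to T/\langle\sigma\rangle$ a {\it theta covering}. Its degree is $\ell^2$ if $\sigma\neq1$, and $\binom\ell2$ if $\sigma=1$. Every theta covering has genus at most $1$, by Lemma~\ref{lem:theta}.

\begin{theorem}\label{main}
Let $f:X\to\PP$ be an indecomposable covering of degree $n>10^4$ and genus $g<\max\{2,\sqrt n/5000\}$ with monodromy group $G$ of product type. Then $t=2$, $G\ge A_\ell^2$, and $f$ is a theta covering. In particular $g\le1$.
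\end{theorem}

More precisely, a product-type covering of genus at most $1$ that is not a theta covering satisfies one of
\begin{equation}\label{eq:range}
t=2,\ \ell\le100;\qquad t=3,\ \ell\le21;\qquad t=4,\ \ell\le9;\qquad t=5,\ \ell=5.
\end{equation}
We do not enumerate these remaining cases, and we give no degree bound for almost simple groups. For classical groups acting on $1$-spaces, the bound $10^4$ is proved in \cite{FGM2}.

The argument also applies to $A_\ell$ and $S_\ell$ acting on pairs. Together with the classification in \cite{NZ}, it shows that one construction underlies the nonsolvable ramification tables of both \cite{NZ} and \cite{NZ2}.

\begin{corollary}\label{cor}
Fix $g$. Let $f:X\to\PP$ be an indecomposable covering of genus $g$ and degree $n\gg_g0$ with $\Mon(f)\ne A_n,S_n$. Then either the Galois closure of $f$ has genus at most $1$, or $f$ is a theta covering.
\end{corollary}

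The proof of Theorem~\ref{main} does not use the classification of finite simple groups. It has three steps:
\begin{itemize}
\item[1)] for $t\ge3$, we compare the fixed point ratio with a larger class function to which Scott's inequality applies (Propositions \ref{prop:t4}--\ref{prop:g2});
\item[2)] for $t=2$, the ramification singles out a Euclidean orbifold, and hence the group $E$ (Proposition~\ref{prop:euclid});
\item[3)] after pulling back to $E$, a Riemann--Hurwitz estimate leaves only theta maps (Proposition~\ref{prop:theta}).
\end{itemize}
The class function in 1) is a trace against the noise operator of Boolean analysis; genera of different actions are also compared in \cite{GS}. The principle in 2), that small genus forces almost Galois ramification, goes back to Do and Zieve and is central in \cite{NZ,NZ2}. The maps $h$ in case (a) with $|\Gamma|=2$ were studied by Frey and Kani \cite{FK}.

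\section{Preliminaries}

\noindent{\it Notation.}
For $y\in G$, let $|y|$ be its order, $\fpr(y)$ its fixed point ratio, and $\OR(y)$ its number of orbits divided by $n$. For partitions $\lambda,\lambda'$, let $\#\lambda$ be the number of parts and put
\[
\langle\lambda,\lambda'\rangle=\sum_{a\in\lambda,\,b\in\lambda'}\gcd(a,b).
\]

\smallskip\noindent{\it Monodromy.}
Let $x_1,\dots,x_r\ne1$ be branch cycles of $f$. They generate $G$ and have product $1$. Their {\it type} is the list of their orders. For a function $\psi$ on $G$ put
\[
\chi=\sum_{i=1}^r\Bigl(1-\frac1{|x_i|}\Bigr)-2,\qquad
\I(\psi)=\sum_{i=1}^r\frac1{|x_i|}\sum_{1\ne y\in\langle x_i\rangle}\psi(y).
\]
A transitive $G$-set of size $n'$ with fixed point ratio $\psi$ gives a covering whose genus $g'$ satisfies
\begin{equation}\label{eq:RH}
(2g'-2)/n'=\chi-\I(\psi).
\end{equation}
We also use Scott's inequality \cite{Scott}. If $W$ is a complex representation of $G$ with $W^G=0$, then $\sum_i(\dim W-\dim W^{x_i})\ge2\dim W$.

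\smallskip\noindent{\it Primitive groups.}
Let $G$ be of product type, acting on $\Delta^t$ with $|\Delta|=\ell$. Note that $\ell\ge5$. The {\it base} of $G$ is $B=G\cap S_\ell^t$. Primitivity implies that the image of $G$ in $S_t$ is transitive, and for $t=2$ that $B$ is primitive on each coordinate. Thus $G$ is also transitive on $\Lambda=\Delta\times\{1,\dots,t\}$.

For $y\in G$ and a cycle $c$ of its image in $S_t$, let $a_c$ be the number of fixed points of $y^{|c|}$ on a coordinate in $c$. Then $\fpr(y)=\prod_ca_c/\ell^{|c|}$. We let $\mu\ge2$ denote any lower bound for the number of points of $\Lambda$ moved by a nontrivial element of $B\cap\bigcup_i\langle x_i\rangle$.

\smallskip\noindent{\it Preliminary lemmas.}

\begin{lemma}\label{lem:gap}
For $G$ of product type, $\chi\ge1/42$, and $\chi\ge1/24$ if $t\le6$. If $\chi<1/12$, the type is $(2,4,5)$ or $(2,3,j)$ with $7\le j\le11$.
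\end{lemma}
\begin{proof}
If $\chi\le0$, then $G$ is solvable or $A_5$, see \cite[Lemma 2.3]{GMN}. So $\chi>0$, and the list is the standard one. Only $(2,3,7)$ has $\chi<1/24$. For this type and $t\le6$, the image of $x_3$ in $S_t$ is trivial. Then so are the images of $x_1$ and $x_2$, contradicting transitivity.
\end{proof}

\begin{lemma}\label{lem:noise}
Let $G$ be of product type, $1<q<\ell$, and $\eta=\frac{\ell-q}{(\ell-1)q}$. If $0<\kappa\le\min\{\mu\eta/(\ell-2),\,(\ell-1)\eta^2\}$, then
\[
\frac{2g-2}{n}\ge\frac{\kappa\chi-2q^{-t}}{1+\kappa}.
\]
In particular, $g\le1$ implies $\kappa q^t\le2/\chi$.
\end{lemma}
\begin{proof}
Write $q=1+(\ell-1)s$, so that $0<s<1$ and $\eta=(1-s)/q$. Decompose $\mathbb C^\Delta=\mathbb C\oplus V$, and let $A$ act as $1$ on $\mathbb C$ and as $s$ on $V$. Define
\[
\psi(y)=q^{-t}\,{\rm tr}\bigl(yA^{\otimes t}\bigr)=\prod_c\frac{1-s^{|c|}+s^{|c|}a_c}{q^{|c|}}\ \ge0 .
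\]
The operator $A^{\otimes t}$ acts as $s^k$ on the $G$-module $W_k=\bigoplus_{|J|=k}V^{\otimes J}$. For $k\ge1$ this module has no $L^t$-invariants, as $L$ is transitive. Summing Scott's inequality for the $W_k$ with weights $s^kq^{-t}$ gives
\begin{equation}\label{eq:scott}
\I(\psi)\le\chi+2q^{-t}.
\end{equation}

We claim that $\psi(y)\ge(1+\kappa)\fpr(y)$ for $1\ne y\in\langle x_i\rangle$. We may assume all $a_c>0$, and compare the two products factor by factor. For $|c|=1$ the ratio of the factors is
\[
1+\eta(\ell-a_c)/a_c\ge1+\eta(\ell-a_c)/(\ell-2),
\]
since $a_c=\ell$ or $a_c\le\ell-2$. This proves the claim for $y\in B$.

For $|c|=j\ge2$ the ratio decreases with $a_c$, so it is at least its value at $a_c=\ell$. That value is $\sum_\delta p_\delta(\ell p_\delta)^{j-1}$, where $p=(1,s,\dots,s)/q$ is a probability vector. By Jensen's inequality it is at least $\ell\sum_\delta p_\delta^2=1+(\ell-1)\eta^2$. This proves the claim for $y\notin B$.

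Hence $\I(\psi)\ge(1+\kappa)\I(\fpr)$. Now combine \eqref{eq:RH} and \eqref{eq:scott}.
\end{proof}

\begin{lemma}\label{lem:theta}
A theta covering has genus at most $1$.
\end{lemma}
\begin{proof}
Let $C^\circ=\vartheta^{-1}(E)$, and let $J$ be the generalized Jacobian of the glued curve. This is a semiabelian surface. Up to a translation, $\vartheta$ is the composite of the Abel map $C^\circ\to J$ and a nonzero homomorphism $\alpha:J\to E$. In cases (a) and (b) this is the universal property of $J$ \cite[Ch.~V]{Serre}. In cases (c) and (d) we have $J=\Gm^2$, and $\vartheta$ is a constant times a monomial in the coordinates of the Abel map. These are $(x-P_i)/(x-Q_i)$ in case (c), and $x$, $1-x$ in case (d), where $(P_1,P_2,Q_1)=(0,1,\infty)$.

Suppose $\nu$ is a reflection. Then $X$ is dominated by a component $X'$ of
\[
\{\{x,y\}:\vartheta(x)+\vartheta(y)=c\}\subset{\rm Sym}^2C^\circ .
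\]
In cases (a)--(c), the sum map ${\rm Sym}^2C^\circ\to J$ is injective off the canonical pencil, by Riemann--Roch. In case (d) it is $\{x,y\}\mapsto(xy,(1-x)(1-y))$, which is injective. So $X'$ is rational or birational to a component of a fiber of $\alpha$. Such a component is a coset of a one-dimensional group.

Suppose $\nu(u)=\pm u$. The map $(x,y)\mapsto(v,w)=(y/x,(1-y)/(1-x))$ is injective off the diagonal, since $x=(1-w)/(v-w)$. It takes the curve $\vartheta(y)=\pm\vartheta(x)$ into $v^aw^b=\pm1$. So $X$ is rational.
\end{proof}

\section{Proof of the main theorem}

Until Proposition~\ref{prop:pairs}, the group $G$ is of product type. We begin with $t\ge3$.

\begin{proposition}\label{prop:t4}
If $g\le1$ and $t\ge4$, then $t=4$ and $\ell\le9$, or $t=\ell=5$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:noise} with $q=2\ell/3$. Then $\eta=1/(2\ell-2)$, and we may take
\[
\kappa=\min\Bigl\{\frac{\mu}{2(\ell-1)(\ell-2)},\ \frac1{4(\ell-1)}\Bigr\}.
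\]
For fixed $\mu$, the number $\kappa q^t$ increases with $\ell$ and with $t$. Take $\mu=2$. For $t=6$, $\ell=5$ we get $\kappa q^t>85$, and for $t=5$, $\ell=6$ we get $\kappa q^t>51$. Both contradict $\kappa q^t\le2/\chi$, by Lemma~\ref{lem:gap}.

Now let $t=4$ and $\ell\ge10$. Then $\kappa q^4>27$, so $\chi<1/12$. The image of $G$ in $S_4$ has order divisible by $4$. Among the types in Lemma~\ref{lem:gap}, this is possible only for $(2,3,8)$ and $(2,3,9)$, and only if $x_1,x_2\notin B$. Every nontrivial power of $x_3$ then moves at least $8$ points of $\Lambda$. So we may take $\mu=4$, which gives $\kappa q^4>54>2/\chi$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:t3}
If $g\le1$ and $t=3$, then $\ell\le21$.
\end{proposition}
\begin{proof}
Assume $\ell\ge22$. Let $o_i$ be the order of the image of $x_i$ in $S_3$, and let $N_2$, $N_3$ count the $i$ with $o_i=2$, $3$. Let $\varepsilon$ be the part of $\I(\fpr)$ coming from elements outside $B$. Then \eqref{eq:RH} reads
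\begin{equation}\label{eq:top}
0\ge\frac{2g-2}n=\frac{N_2}2+\frac{2N_3}3-2-\varepsilon+\sum_i\frac{1-\OR(x_i^{o_i})}{o_i}.
\end{equation}
We have $\varepsilon\le N_2/(2\ell)+2N_3/(3\ell^2)$. The images of the $x_i$ have product $1$ and generate a transitive group. It follows that $(N_2,N_3)$ is $(0,2)$, $(0,3)$, $(2,1)$ or $(4,0)$.

Let $\psi_1$ and $\psi_2$ be the fixed point ratios on the transitive $G$-sets $\Lambda$ and $\coprod_{|J|=2}\Delta^J$. Put $F_1=3\ell(\psi_1-\fpr)$ and $F_2=3\ell^3(\psi_2-\fpr)$. The genera of these actions are nonnegative, so \eqref{eq:RH} gives
\[
\I(\fpr)\ge\chi,\qquad \I(F_1)\le2,\qquad \I(F_2)\le2\ell .
\]
The values of $F_1$ and $F_2$ are as follows. For a transposition, $a'$ refers to the fixed coordinate.
\begin{center}
\begin{tabular}{c|c|c|c}
image in $S_3$ & the numbers $a_c$ & $F_1$ & $F_2$\\ \hline
identity & $a_1,a_2,a_3$ & $\ge0$ & $\sum_i(\ell-a_i)\prod_{j\ne i}a_j$\\
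transposition & $a,a'$ & $a'(1-3a/\ell^2)$ & $a(\ell-3a')$\\
$3$-cycle & $a$ & $-3a/\ell^2$ & $-3a$
\end{tabular}
\end{center}
Let $A$ be the value of $\I$ on the function equal to $a'$ on elements mapping to transpositions, and to $0$ elsewhere. From $\I(F_1)\le2$ we get $(1-3/\ell)A\le2+2N_3/\ell$. If $N_2=0$ then $A=0$, and otherwise $N_3\le1$. Hence
\[
A<2.43,\qquad \varepsilon\le(A+2N_3/3)/\ell^2<3.1/\ell^2<0.0065 .
\]

Suppose $(N_2,N_3)$ is $(0,3)$ or $(4,0)$. As $\chi>0$, some $x_i^{o_i}$ is nontrivial, and then $1-\OR(x_i^{o_i})\ge1/\ell$. So \eqref{eq:top} gives $1/(3\ell)\le3.1/\ell^2$, which is false.

For the other two cases, note that $a(\ell-3a')\ge-2\ell a'$. Also $F_2\ge\ell^3\mu\,\fpr/(\ell-2)$ on the nontrivial elements of $B\cap\langle x_i\rangle$. So $\I(F_2)\le2\ell$ yields
\begin{equation}\label{eq:t3}
\chi\le\frac{(2+2N_3+2A)(\ell-2)}{\mu\ell^2}+\varepsilon<
\begin{cases}0.248/\mu+0.0065&\text{in case }(0,2),\\ 0.367/\mu+0.0065&\text{in case }(2,1).\end{cases}
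\end{equation}
If $o_i=3$, a nontrivial element of $B\cap\langle x_i\rangle$ has three conjugate components, so it moves at least $6$ points of $\Lambda$.

Consider case $(0,2)$. Taking $\mu=2$ gives $\chi<2/15$. So $r=3$, and the type is $(3,3,4)$ or $(2,3,3j)$ with $j\ge3$. The generator in $B$ has order $4$ or $2$ respectively. In the first case we may take $\mu=4$, and \eqref{eq:t3} contradicts $\chi=1/12$. In the second, the generator of order $3$ has $\ell$ orbits on $\Lambda$, so by transitivity the involution moves at least $2\ell-2$ points. We may then take $\mu=6$, and \eqref{eq:t3} contradicts $\chi\ge1/18$.

Consider case $(2,1)$. Suppose some $x_i$ with $o_i=2$ is an involution. It has $a=\ell$, and it contributes $a'/2$ to $A$, so $a'\le4$. Then
\[
2\ell\ge\I(F_2)\ge\tfrac12\ell(\ell-3a')-2\ell(A-a'/2)-2\ell .
\]
This gives $\ell\le8+a'+4A<22$, a contradiction. Hence both $x_i$ with $o_i=2$ have order at least $4$, and $\chi\ge1/6$. By \eqref{eq:t3} we have $\chi<0.2$, so $r=3$. If $o_i=2$, the elements of $B\cap\langle x_i\rangle$ are squares, and hence even on $\Lambda$. So we may take $\mu=3$, and \eqref{eq:t3} contradicts $\chi\ge1/6$.
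\end{proof}

\begin{proposition}\label{prop:g2}
If $t\ge3$ and $n>10^8$, then $2g-2\ge\sqrt n/500$.
\end{proposition}
\begin{proof}
For $t\ge4$, apply Lemma~\ref{lem:noise} with $q=2\ell/3$ and $\kappa=\ell^{-2}$. As $2\ell/3\ge\ell^{0.74}$, we have $\kappa q^t\ge\frac49n^{0.37}>168$. With $\chi\ge1/42$ this gives $2g-2\ge n/(84(\ell^2+1))\ge\sqrt n/90$.

For $t=3$ we have $\ell\ge465$. Take $q=10\sqrt\ell<\ell/2$. Then $\eta\ge1/(2q)$, so $\kappa=1/(q\ell)$ is allowed, and $2q^{-3}=\kappa/50$. With $\chi\ge1/24$ this gives $2g-2\ge n\kappa(\frac1{24}-\frac1{50})/(1+\kappa)\ge\sqrt n/500$.
\end{proof}

We turn to $t=2$. Until Proposition~\ref{prop:pairs} we assume
\begin{equation}\label{eq:hyp}
t=2,\qquad\ell\ge101,\qquad(4g-4)/\ell\le0.001 .
\end{equation}
The actions of $G$ on $\Lambda$ and on $\{1,2\}$ give coverings $Z\xrightarrow{h}T\to\PP$ of degrees $\ell$ and $2$, with $\Mon(h)\ge L$. Let $\sigma$ be the involution of $T$ over $\PP$. A point of $\Delta^2$ is a pair of points of $\Lambda$, one from each block, so $X$ is the curve \eqref{eq:X}. The corresponding curve $Y$ of ordered pairs is irreducible, since $B$ is transitive on $\Delta^2$.

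For $Q\in T$, let $\lambda_Q$ be the partition of $\ell$ formed by the ramification indices of $h$ over $Q$. Put
\[
N_Q=\tfrac12(\#\lambda_Q+\#\lambda_{\sigma Q}),\qquad d_Q=N_Q-\langle\lambda_Q,\lambda_{\sigma Q}\rangle/\ell\ \ge0,\qquad \D=\sum_Qd_Q .
\]
The curve $Y$ has $\langle\lambda_Q,\lambda_{\sigma Q}\rangle$ points over $Q$. Hence the first projection $Y\to Z$ has total ramification $\ell\D$. Let $F$ be the number of ramification points of the double covering $Y\to X$. Comparing the Riemann--Hurwitz formulas for these two maps gives
\begin{equation}\label{eq:D}
\D=2-2g_Z+(F+4g-4)/\ell .
\end{equation}

To compute $F$, let $\sigma Q=Q$. Near a point of index $a$ over $Q$, the branches of $Y$ through the diagonal are $z'=\zeta z$ with $\zeta^a=-1$. Swapping $z$ and $z'$ inverts $\zeta$. So $F$ is the total number of odd parts of the $\lambda_Q$ with $\sigma Q=Q$.

Put $\rho(a,b)=a+b-2\gcd(a,b)$. For $a\ne b$ it is at least each of $|a-b|$, $\max(a,b)/2$ and $(a+b)/3$. For a given $Q$, let $n_a$ be the average of the multiplicities of the part $a$ in $\lambda_Q$ and $\lambda_{\sigma Q}$. If $en_e>\ell/2$ for some $e$, put
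\[
e_Q=e,\qquad\theta_Q=1-en_e/\ell<\tfrac12,\qquad w_Q=\sum_an_a\rho(a,e)/e .
\]
Otherwise put $e_Q=\infty$. These quantities are the same at $Q$ and at $\sigma Q$.

\begin{lemma}\label{lem:local}
\begin{itemize}
\item[(1)] If $e_Q<\infty$, then $d_Q\ge(1-\theta_Q)w_Q$, $\ \theta_Q\ell\le2e_Qw_Q$, and $|N_Q-\ell/e_Q|\le w_Q$.
\item[(2)] If $e_Q=\infty$, then $N_Q\le6d_Q$.
\item[(3)] If $\sigma Q=Q$ and $d_Q<1/3$, then all parts of $\lambda_Q$ are equal.
\end{itemize}
\end{lemma}
\begin{proof}
The matrix $(\gcd(a,b))$ is positive semidefinite, since $\gcd(a,b)$ counts the common $a$-th and $b$-th roots of unity. Hence $\langle\lambda_Q,\lambda_{\sigma Q}\rangle\le\sum n_an_b\gcd(a,b)$, that is,
\[
d_Q\ge\frac1{2\ell}\sum_{a,b}n_an_b\,\rho(a,b).
\]
Keeping only the terms with $a=e_Q$ or $b=e_Q$ gives the first inequality of (1). The other two follow from $a\le2\rho(a,e_Q)$ and $|a-e_Q|\le\rho(a,e_Q)$ for $a\ne e_Q$.

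The bound $\rho\ge(a+b)/3$ gives $d_Q\ge\frac13\sum_an_a(1-an_a/\ell)$, which proves (2). In (3), if two sizes occur, then every part lies in a pair of unequal parts. The same bound then gives $d_Q\ge\frac1{3\ell}\sum_{a\in\lambda_Q}a=\frac13$.
\end{proof}

We refer to the numbers $e_Q\ne1$ as the {\it marking} of $T$.

\begin{proposition}\label{prop:euclid}
Either $h$ is a theta map of kind {\rm(a)} and $\sigma$ is a reflection, or $g_T=0$. In the second case $g_Z\le2$ and $\D\le4.001$. Moreover, after replacing every $e_Q\ge11$ by $\infty$, the marking is $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, $(2,2,\infty)$ or $(\infty,\infty)$.
\end{proposition}
\begin{proof}
The involution $\sigma$ has $2g_T+2$ fixed points, so $F\le(2g_T+2)\ell$. If $g_T\ge2$, then $2g_Z-2\ge\ell(2g_T-2)$, and \eqref{eq:D} gives $\D<0$, which is impossible.

Let $g_T=1$, so that $\sigma$ is a reflection. The total ramification $R=2g_Z-2$ of $h$ is positive, since $\Mon(h)$ is nonabelian. By \eqref{eq:D} we have $\D\le4.001-R$, so $R$ is $2$ or $4$. If $R=4$, then all $e_Q=1$, all $\theta_Q\le8/\ell$, and $\sum w_Q=4$. Lemma~\ref{lem:local} then gives $\D>3$, a contradiction. So $g_Z=2$.

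Let $g_T=0$. Then $\D\le4.001-2g_Z$, and so $g_Z\le2$. By Riemann--Hurwitz for $h$,
\begin{equation}\label{eq:chie}
\chi_e:=\sum_Q\Bigl(1-\frac1{e_Q}\Bigr)-2=\frac1\ell\Bigl(2g_Z-2+\sum_Q\bigl(N_Q-\ell/e_Q\bigr)\Bigr).
\end{equation}
Since $w_Q\le2d_Q$, Lemma~\ref{lem:local} gives $-10.01/\ell\le\chi_e\le22.01/\ell$. If no $e_Q$ is infinite, it gives $\chi_e\le6.01/\ell$.

The marking descends to $T/\langle\sigma\rangle$, with entries $2e_Q$ at the two fixed points. The corresponding sum there is $\chi_e/2$. The descended marking is not $(2,3,7)$, since two of its entries are even or infinite. So if $\chi_e>0$, then $\chi_e\ge1/12$, and $\chi_e\ge1/3$ if some $e_Q=\infty$. This contradicts the bounds above.

Hence $-1/10<\chi_e\le0$. As $\sigma$ has only two fixed points, it cannot preserve a marking $(2,3,j)$ with $j\ge4$. What remains are the markings in the statement, together with $(2,2,e)$ and $(e,e')$ for $11\le e,e'\le\infty$.
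\end{proof}

Assume now that $g_T=0$, and make the replacement. Call the points with $e_Q=\infty$ {\it ends}, and let $m$ be the number of points of $Z$ above them. The complement of the ends is a Euclidean orbifold. Let $E$ be the quotient of its universal cover $\mathbb C$ by the translations in the deck group. Then $E$ is an elliptic curve or $\Gm$, and $\bar E\to T$ is Galois with cyclic group $\Gamma$, of order $k$ say. The involution $\sigma$ lifts to an automorphism $\nu$ of $E$ normalizing $\Gamma$. If $\sigma$ fixes a point with $e_Q=1$, we choose $\nu$ to fix a point above it. Then $\nu$ is an involution with a fixed point in $E$, that is, a reflection.

Let $\vartheta:C\to\bar E$ be the pullback of $h$. Since $L$ is perfect, $\Mon(\vartheta)\ge L$. Hence $C$ is irreducible, and $\vartheta$ has no nontrivial cyclic subcovering. In particular, the total ramification $R$ of $\vartheta$ over $E$ is positive, and
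\begin{equation}\label{eq:coprime}
\text{if $E=\Gm$ and $g_C=0$, the orders of the zeros and poles of $\vartheta$ have gcd $1$.}
\end{equation}

In the next formulas $Q$ runs over the points that are not ends. By Abhyankar's lemma,
\[
R/k=\sum_Q\sum_{a\in\lambda_Q}\bigl(a-\gcd(a,e_Q)\bigr)/e_Q .
\]
Put $W=\sum_Qw_Q$. We have $\rho(a,e)=2(a-\gcd(a,e))+(e-a)$. Together with \eqref{eq:chie}, in which now $\chi_e=0$, this gives
\begin{equation}\label{eq:W}
W=2R/k+2-2g_Z-m .
\end{equation}
Also $R/k\le W\le2\D\le8.002$, so that $m\le W+2$.

\begin{proposition}\label{prop:theta}
The map $\vartheta$ is a theta map. Moreover, either $\nu$ is a reflection, or $\vartheta$ is of kind {\rm(d)}, $\Gamma=1$ and $\nu(u)=-u$.
\end{proposition}
\begin{proof}
The following table lists the possible actions of $\sigma$ on the marking.
\begin{center}
\begin{tabular}{c|c|c|c|c|c}
row & marking & $k$ & $e_Q$ at the fixed points & $F_0$ & $M(W)$\\ \hline
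1 & $(2,2,2,2)$ & $2$ & $1,1$ & $2$ & $2W^2$\\
2 & $(3,3,3)$ & $3$ & $1,3$ & $4/3$ & $6W^2$\\
3 & $(2,4,4)$ & $4$ & $1,2$ & $1$ & $4W^2+2W$\\
4 & $(2,2,2,2)$ & $2$ & $2,2$ & $0$ & $4W^2+2W$\\
5 & $(\infty,\infty)$ & $1$ & $\infty,\infty$ & $0$ & $2W^2+W+2$\\
6 & $(2,2,\infty)$ & $2$ & $1,\infty$ & $1$ & $2W^2+W+2$\\
7 & $(\infty,\infty)$ & $1$ & $1,1$ & $2$ & $2W^2$
\end{tabular}
\end{center}
We claim that $F+\ell\sum\theta_Qw_Q\le\ell F_0+M(W)$ in each row. Indeed, $\theta_Q\ell\le2e_Qw_Q$, and $w_Q\le W/2$ if $\sigma Q\ne Q$. A fixed point has at most $\ell$ odd parts if $e_Q=1$, and at most $2w_Q$ if $e_Q=2$. The ends have $m\le W+2$ parts in total. At a fixed point with $e_Q=3$ there are at most $\ell/3+2n_1/3$ odd parts, while $\theta_Q\ell\le6w_Q-3n_1$. As $w_Q\ge2/3$ when $n_1>0$, such a point contributes at most $\ell/3+6w_Q^2$. Summing these bounds proves the claim.

By \eqref{eq:hyp}, \eqref{eq:D} and Lemma~\ref{lem:local}(1), we obtain
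\begin{equation}\label{eq:master}
W+\sum_{Q\text{ an end}}d_Q\le2-2g_Z+F_0+M(W)/\ell+0.001 .
\end{equation}

{\it Rows 1--4.} Here $R=2g_C-2$ is even, and $m=0$. The function $W-M(W)/\ell$ increases on $[0,8.002]$. So \eqref{eq:master} remains true when $W$ is replaced by any smaller nonnegative number.

In rows 1--3 we have $F_0=4/k$. If $R\ge4$, we may by \eqref{eq:W} substitute $W=8/k+2-2g_Z$. This gives $4/k\le M(8/k+2)/101+0.001$. For $k=2,3,4$ the left side is $2$, $4/3$, $1$, while the right side is less than $0.72$, $1.3$, $0.72$. Hence $R=2$, and $\vartheta$ is of kind (a). In row 4 we substitute $W=4-2g_Z$, using $R\ge2$, and get $2<0.72$. So row 4 does not occur.

{\it Rows 5--7.} Here $W\le8$ is an integer, by \eqref{eq:W}. Then \eqref{eq:master} gives $W\le5$, so that $M(W)/\ell<0.6$. Applying \eqref{eq:master} again,
\begin{equation}\label{eq:int}
W\le2-2g_Z+F_0 .
\end{equation}

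In row 5 we have $\nu(u)=-u$ and $W=R=2g_Z-2+m$. By \eqref{eq:int}, $g_Z=0$ and $R\le2$. If $R=1$, then $m=3$ and $\vartheta$ is of kind (d). If $R=2$, then $m=4$, and \eqref{eq:master} gives $\sum d_Q\le12/\ell+0.001<1/3$ over the ends. By Lemma~\ref{lem:local}(3), all parts at the ends are then multiples of $\ell/2$, or all are multiples of $\ell/3$. This contradicts \eqref{eq:coprime}.

In row 6, $\vartheta$ has the same partition over $0$ and over $\infty$, and $R=2g_C-2+2m$. By \eqref{eq:W} and \eqref{eq:int}, $2g_C+m\le3$. The cases $(g_C,m)=(1,1)$ and $(0,2)$ are kinds (b) and (c). The case $(0,1)$ has $R=0$. In the case $(0,3)$ we have $W=3$, and \eqref{eq:master} gives $d_Q\le23/\ell+0.001<1/3$ at the end. Then all three parts equal $\ell/3$, contradicting \eqref{eq:coprime}.

In row 7 we have $W=R=2g_Z-2+m\le4-2g_Z$. If $g_Z\ge1$, this forces $g_Z=1$ and $m=2$, which is kind (b). So let $g_Z=0$. Let $\lambda,\lambda'$ be the partitions at the two ends, with $\#\lambda\le\#\lambda'$. The sum of the $d_Q$ over the ends is $m-2\langle\lambda,\lambda'\rangle/\ell$, and $M(W)\le32$. So \eqref{eq:master} gives
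\begin{equation}\label{eq:ends}
\langle\lambda,\lambda'\rangle\ge(m-3.16)\ell .
\end{equation}
Since $\langle\lambda,\lambda'\rangle\le\ell\cdot\#\lambda$, it follows that $\#\lambda'\le3$.

Suppose $\#\lambda'=3$. Then \eqref{eq:ends} says that
\[
\sum_{a\in\lambda,\,b\in\lambda'}(b-\gcd(a,b))\le0.16\ell .
\]
A part $b$ of $\lambda'$ that fails to divide some part of $\lambda$ contributes at least $b/2$ to this sum. So the parts of $\lambda'$ dividing every part of $\lambda$ add up to at least $0.68\ell$. They are proper divisors of $\ell$. Hence the two largest of them satisfy $b_1\ge\ell/3$ and $b_2\ge\ell/6$. Now $\gcd(b_1,b_2)$ divides every part of $\lambda$ and of $\lambda'$, so it is $1$ by \eqref{eq:coprime}. Thus $b_1b_2\mid\ell$, which contradicts $b_1b_2\ge\ell^2/18$.

So $\#\lambda'\le2$. As $R>0$, either $m=3$, which is kind (d), or $\lambda=(a,b)$ and $\lambda'=(a',b')$. In the latter case the four gcds in $\langle\lambda,\lambda'\rangle$ add up to at least $0.84\ell$. They are pairwise coprime, by \eqref{eq:coprime} and the relation $a+b=a'+b'$. We may assume that $\gamma=\gcd(a,a')\ge0.21\ell$. Suppose $a\ne a'$, so that $\gamma\le\ell/2$. The products of $\gamma$ with the other three gcds divide $a$, $a'$ and $a-a'$ respectively, so these three gcds are at most $4$. Then $0.84\ell\le\ell/2+12$, which is false. Hence $\lambda=\lambda'$, and $\vartheta$ is of kind (c).

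Finally, in rows 1--3, 6 and 7 the involution $\sigma$ fixes a point with $e_Q=1$, so $\nu$ is a reflection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose $t\ge3$. If $g\le1$, Propositions \ref{prop:t4} and \ref{prop:t3} give $n\le21^3<10^4$. If $g\ge2$, the hypothesis on $g$ forces $n>10^8$, and then it contradicts Proposition~\ref{prop:g2}.

Hence $t=2$, and \eqref{eq:hyp} holds. By Propositions \ref{prop:euclid} and \ref{prop:theta}, $f$ is a theta covering. Then $g\le1$ by Lemma~\ref{lem:theta}. The same propositions give \eqref{eq:range}.

A theta map has total ramification $1$ or $2$ over $E$. So the primitive group $\Mon(h)$ contains a nontrivial element moving at most $4$ points. As $\ell>8$, it contains $A_\ell$, by Jordan's theorem \cite[\S3.3]{DM}. The intersection of $B$ with either factor $S_\ell$ is a normal subgroup of $\Mon(h)$ containing $L$. Hence $G\ge A_\ell^2$.
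\end{proof}

We now treat the action on pairs.

\begin{proposition}\label{prop:pairs}
Fix $g$ and let $\ell\gg_g0$. A genus-$g$ covering of $\PP$ whose monodromy group is $A_\ell$ or $S_\ell$ acting on $2$-subsets is a theta covering.
\end{proposition}
\begin{proof}
Let $h:Z\to T=\PP$ correspond to the action on $\ell$ points, and put $\sigma=1$. Then $X$ is again the curve \eqref{eq:X}, and we keep the notation above. Lemma~\ref{lem:local} applies unchanged. Implied constants depend only on $g$.

The projection $Y\to Z$ now has degree $\ell-1$, and its total ramification is still $\ell\D$. So
\[
\D=(1-1/\ell)(2-2g_Z)+(F+4g-4)/\ell .
\]
The branches of $Y$ through the diagonal are $z'=\zeta z$ with $\zeta^a=1\ne\zeta$. Hence $F$ is the total number of even parts of the $\lambda_Q$, and $F\le2\ell+2g_Z-2$. It follows that $g_Z\le2$ and $\D=O(1)$.

By \eqref{eq:chie}, $\chi_e=O(1/\ell)$. So after replacing every $e_Q\ge11$ by $\infty$, the marking is $(2,3,6)$ or one of the five in Proposition~\ref{prop:euclid}. Define $E$, $\Gamma$ and $\vartheta$ as before. Then \eqref{eq:coprime} and \eqref{eq:W} hold, and $W$ and $m$ are bounded. Lemma~\ref{lem:local}(1) gives $\theta_Q=O(1/\ell)$. Hence $F=\ell F_0+O(1)$, where $F_0$ is the sum of $1/e_Q$ over the points with $e_Q$ finite and even. Thus \eqref{eq:master} holds with its last two terms replaced by $O(1/\ell)$.

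If $E$ is elliptic, this inequality reads $2R\le kF_0+O(1/\ell)$. We have $kF_0=0$ for the marking $(3,3,3)$, which is therefore impossible. For the other three markings, $kF_0=4$ and $k$ is even. So $R=2$, and we take $\nu$ to be the involution in $\Gamma$, which is a reflection.

For $(2,2,\infty)$ we have $F_0=1$, and the argument for row 6 applies. Again $\nu$ is the involution in $\Gamma$. For $(\infty,\infty)$ we have $F_0=0$, and the argument for row 5 applies, with $\nu=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By \cite[Theorem 1.1]{NZ}, for $n\gg_g0$ one of the following holds:
\begin{itemize}
\item $G$ is $A_\ell$ or $S_\ell$ acting on pairs;
\item $A_\ell^2\le G\le S_\ell\wr S_2$ and $g\le1$;
\item $f$ is equivalent to a power map, a Chebyshev polynomial, or a composition factor of a Latt\`es map.
\end{itemize}
Proposition~\ref{prop:pairs} and Theorem~\ref{main} treat the first two cases. In the third, the Galois closure has genus at most $1$.
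\end{proof}

\begin{rem}
The proof of Lemma~\ref{lem:theta} gives equations. For example, take $\vartheta(x)=x^a(1-x)^b$ with $\gcd(a,b)=1$, together with $\Gamma=1$ and $\nu(u)=c^a/u$. Then $X$ is parametrized by $xy=cs^b$ and $(1-x)(1-y)=s^{-a}$. The covering is the Laurent polynomial of degree $(a+b)^2$ given by
\[
f(s)=\vartheta(x)+\vartheta(y),\qquad x+y=1+cs^b-s^{-a},\qquad xy=cs^b .
\]
Laurent polynomials of product type also appear in M\"uller's classification \cite{Mul}.
\end{rem}

\end{document}
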